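\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{subsection}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\W}{\mathbb{W}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\infl}{\mathrm{inf}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Fil}{Fil}
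\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\coAlg}{coAlg}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\triv}{triv}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}

\title{Koszul duality without divided powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine what Koszul duality remembers about a simply connected
$E_\infty$-coalgebra in $p$-complete spectra, assuming neither divided
powers nor conilpotence. Its primitives form a partition Lie algebra
over the sphere, whose Chevalley--Eilenberg coalgebra is the fibre of
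the map from the coalgebra to its Frobenius perfection. We deduce a
version of Quillen's equivalence between Lie algebras and coalgebras
over the $p$-complete sphere. We also obtain a classification: over the
spherical Witt vectors of an algebraically closed field, a simply
connected coalgebra with locally finite Frobenius (for instance, one of
finite type) is the same thing as a $p$-adic homotopy type with a local
system of partition Lie algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Koszul duality relates the algebras over an operad to the coalgebras
over a dual cooperad. The model for it is a theorem of Quillen
\cite{Qu}: over $\mathbb{Q}$, a simply connected cocommutative
coalgebra is determined by the Lie algebra of its derived primitives,
and this gives an equivalence of homotopy theories. The duality was
extended to dg-operads by Ginzburg--Kapranov \cite{GK} and to operads
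in spectra by Ching \cite{Ch}. Understanding it for spectra was the
main application proposed by Chu and Haugseng \cite{CH} for their
theory of enriched $\infty$-operads.

Away from characteristic zero, the bar construction produces coalgebras
with \emph{divided powers}, whose comultiplications land in homotopy
orbits. A good deal is known about these. Francis and Gaitsgory
\cite{FG} proved a duality theorem in pro-nilpotent categories and
conjectured a general one, and Ching and Harper \cite{ChH} treated
connected algebras in spectra. Heuts \cite{He} disproved the conjecture
and found the largest subcategories on which duality with divided
powers holds.

However, many coalgebras of interest, such as the suspension spectrum
of a space or the dual of a finite $E_\infty$-ring, do not come with
divided powers. For these the analogue of Quillen's theorem is false:
the mod $p$ cochains of a finite space are formally \'etale, so their
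Koszul dual vanishes (see the introduction of \cite{BB}). Two separate
theories have therefore developed.
\begin{itemize}
\item Brantner and Mathew \cite{BM} showed that infinitesimal objects
  over a field, namely formal moduli problems, are classified by
  \emph{partition Lie algebras}. Roca i Lucio \cite{RL} has studied a
  variant of these with infinite sums as part of the structure.
\item Mandell \cite{Ma} and Bachmann--Burklund \cite{BB} embedded
  $p$-adic homotopy types in $E_\infty$-(co)algebras over
  $\overline{\mathbb{F}}_p$. There are spherical versions due to Yuan
  \cite{Yu}, Antieau \cite{An} and Riedel \cite{Ri}.
\end{itemize}
In this paper we show that, over the sphere, Lie algebras and homotopy
types together account for all simply connected coalgebras of finite
type, once the residue field is algebraically closed.

\subsection{Main Results}

Let $\W$ be the spherical Witt vectors of a perfect field $k$ of
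characteristic $p$; for $k=\Fp$ this is the $p$-complete sphere. Let
$\V$ be the $\infty$-category of $p$-complete $\W$-modules. By a
\emph{coalgebra} we mean a non-counital (equivalently, coaugmented)
$E_\infty$-coalgebra $C$, and we call it \emph{simply connected} if
$\pi_iC=0$ for $i\leq 1$.

A bounded below coalgebra in $\V$ has a Frobenius $\varphi$. We say
that $C$ is \emph{perfect} if $\varphi$ is invertible, and
\emph{infinitesimal} if $\varphi$ is locally nilpotent on mod $p$
homology. Inverting $\varphi$ gives a perfect coalgebra $C^{\perf}$.

In \S\ref{sec:prim} we study the derived primitives $\Prim C$ by
filtering the commutative operad by arity. In \S\ref{sec:kd} we
construct the monad that acts on them and prove the following two
theorems. Here $\Lie(V)$ denotes the free spectral Lie algebra on $V$,
with bracket of degree $-1$.

\begin{theorem}\label{thm:A}
There is a monad $\LL$ on $\V$ that preserves sifted colimits, with a
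natural cofibre sequence
\[ \Lie(V)\to\LL(V)\to\Sigma^{-1}\Lie(V)^{(1)}, \]
where $(-)^{(1)}$ is the Frobenius twist, and an adjunction
\[ \CE:\Alg_{\LL}(\V)\rightleftarrows\coAlg(\V):\Prim. \]
The adjunction restricts to an equivalence between simply connected
$\LL$-algebras (Definition~\ref{def:sc}) and simply connected
infinitesimal coalgebras.
\end{theorem}

\begin{theorem}\label{thm:B}
For every simply connected coalgebra $C$ there is a natural fibre
sequence of coalgebras
\[ \CE(\Prim C)\to C\to C^{\perf}. \]
The first map is an equivalence if and only if $C$ is infinitesimal,
and $\Prim C\simeq 0$ if and only if $C$ is perfect.
\end{theorem}

Thus a single homology operation decides whether Koszul duality holds
for $C$. In \S\ref{sec:class} we identify the information that is lost
and put it back. Call $C$ \emph{locally finite} if each homology class
lies in a finite-dimensional $\varphi$-stable subspace over $k$. This
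is automatic if $C$ has finite type.

\begin{theorem}\label{thm:C}
Suppose $k$ is algebraically closed. The $\infty$-category of simply
connected locally finite coalgebras is equivalent to that of pairs
$(X,\g)$, where $X$ is a pointed simply connected $p$-complete space
and $\g$ is a local system of simply connected $\LL$-algebras on $X$.
The pair $(X,\g)$ corresponds to the coaugmented coalgebra
\[ \colim_{x\in X}\,\bigl(\W\oplus\CE(\g_x)\bigr). \]
Conversely, $X$ is the space of grouplike elements of the coalgebra,
and the fibre of $\g$ at the base point is its Lie algebra of
primitives. In particular, such a coalgebra is the chains on a space
if and only if its primitives vanish.
\end{theorem}

The computation underlying all three theorems is
Theorem~\ref{thm:layers}. It combines the Segal conjecture for smash
powers \cite{BR} with the fixed points of partition complexes
\cite{ADL,AB}. Here it is essential to work over the sphere, and we make
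no claims about coalgebras over a field or about coalgebras that are
not simply connected.

Several other ingredients are borrowed. The arity filtration is used as
in \cite{HeG,He}, the passage through filtered objects follows
\cite{FG,BM}, and the tower in \S\ref{sub:fibres} is Ganea's \cite{Ga}.
The Frobenius comes from \cite{NS,Yu}; see \cite{Ni} for the
generalized Segal conjecture and the Frobenius of bounded below
coalgebras. We claim no novelty for \S\ref{sub:segal}, or for
Proposition~\ref{prop:mandell}, which is a form of the results of
\cite{Ma,BB,Yu,An,Ri}. We include proofs of the versions we need.

\subsection{Notation and Terminology}

\begin{itemize}
\item The ring $\W$ of \cite[Example 5.2.7]{Ell2} is a connective
  $p$-complete $E_\infty$-ring with $\Fp\otimes\W\simeq k$. As a
  spectrum it is a completed sum of copies of $\Sph$. Its
  endomorphisms correspond to those of $k$. We write $\sigma$ for the
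  lift of $x\mapsto x^p$, and $V^{(1)}$ for the base change of $V$
  along $\sigma$.
\item Colimits, tensor products and Tate constructions are implicitly
  $p$-completed. The $\infty$-category $\V$ is compactly generated by
  $\W/p$.
\item We put $H_*V=\pi_*(\Fp\otimes V)$, a graded $k$-vector space. It
  detects equivalences and connectivity of bounded below objects of
  $\V$.
\item An object is \emph{$d$-connective} if $\pi_i=0$ for $i<d$. An
  \emph{$e$-map} is a map whose underlying cofibre is $e$-connective.
  The \emph{layers} of a tower are its first stage and the fibres of
  its maps.
\item The letter $\D$ denotes a stable presentably symmetric monoidal
  $\infty$-category with unit $\one$. We give
  $\Fil(\D)=\Fun(\mathbb{N},\D)$ the Day convolution. The colimit
  functor $c\colon\Fil(\D)\to\D$ and the associated graded functor
  $\gr$ are symmetric monoidal. We write $rV$ for
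  $0\to V=V=\cdots$. Connectivity in $\Fil(\V)$ is measured degreewise.
\item The $\infty$-category $\coAlg(\D)$ is presentable
  \cite[\S3.1]{Ell1}, and its colimits are computed in $\D$. We write
  $C_+=\one\oplus C$ for the counital coalgebra associated to $C$.
  Finite products of counital coalgebras are tensor products.
\item For a space $X$, let $\W[X]$ be the counital coalgebra
  $\colim_X\one$. For pointed $X$, let $\widetilde{\W}[X]$ be its
  reduced part. The right adjoint of $\widetilde{\W}[-]$ is the space
  of grouplike elements, $\Pt(C)=\Map(\widetilde{\W}[S^0],C)$.
\end{itemize}

\begin{definition}
Let $\Pi_n$ be the nerve of the poset of proper non-trivial partitions
of $\{1,\dots,n\}$, and $\Pi_n^\diamond$ its unreduced suspension. Put
$K_n=\Sigma\Pi_n^\diamond$ for $n\geq2$, and $K_1=S^0$.
Non-equivariantly, $K_n$ is a wedge of $(n-1)$-spheres. Writing
$K_n^\vee$ for its Spanier--Whitehead dual, we define
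\[ D_nV=(K_n^\vee\otimes V^{\otimes n})_{h\Sigma_n},\qquad
   L_nV=(K_n^\vee\otimes V^{\otimes n})^{h\Sigma_n}, \]
and $\Lie(V)=\bigoplus_{n\geq1}D_nV$.
\end{definition}

\section{The Primitives of a Coalgebra}\label{sec:prim}

In this section we show that $\Prim C$ and $\Pt(C)$ are approximated by
the fibres of $\varphi$ and $\varphi-1$, respectively. In
\S\ref{sub:tower} we write both as limits of towers with layers $L_nC$.
We recall the Frobenius in \S\ref{sub:segal} and compute the layers in
\S\ref{sub:layers}. In \S\ref{sub:fibres} we turn the resulting
estimates into vanishing theorems.

\subsection{The Arity Tower}\label{sub:tower}

We regard the non-unital commutative operad $\Com$ as an
$\infty$-operad enriched in spectra. For any such operad $\mathcal{O}$,
an $\mathcal{O}$-coalgebra in $\D$ is an $\mathcal{O}$-algebra in
$\operatorname{Ind}(\D^{\op})$, formed in a larger universe, whose
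underlying object lies in $\D^{\op}$. Restriction along the augmentation
of $\Com$ gives a colimit-preserving functor
$\triv\colon\D\to\coAlg(\D)$. We let $\Prim$ be its right adjoint, and
write $\delta\colon C\to(C^{\otimes n})^{h\Sigma_n}$ for the
comultiplications of a coalgebra.

\begin{proposition}\label{prop:tower}
For $B,C\in\coAlg(\D)$, the space $\Map(B,C)$ is the limit of a tower
with $\Map_1(B,C)=\Map_{\D}(B,C)$ and fibre sequences
\[ \Map_n(B,C)\to\Map_{n-1}(B,C)\xrightarrow{o_n}
   \Map_{\D}(B,\Sigma L_nC). \]
If $f$ is the underlying map of $x\in\Map_{n-1}(B,C)$, then the
composite of $o_n(x)$ with the map
$\Sigma L_nC\to(C^{\otimes n})^{h\Sigma_n}$ induced by
$S^0\to\Pi_n^\diamond$ is $\delta f-f^{\otimes n}\delta$. All of this
is natural in $B$, in $C$, and in exact symmetric monoidal functors.
\end{proposition}

\begin{proof}
We use the standard cell structure on $\Com$; see
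\cite[\S4 ff.]{He}. Let $\Com_n$ be the operad freely generated by the
truncation of $\Com$ to arities $\leq n$. Then $\Com=\colim\Com_n$, and
$\Com_n$ is the pushout of $\Com_{n-1}$ along the map of free operads
generated in arity $n$ by $\Com_{n-1}(n)\to\Com(n)=\Sph$. The spectrum
$\Com_{n-1}(n)$ is the colimit of the constant diagram $\Sph$ over the
poset of trees with $n$ labelled leaves and at least two vertices, all
of arity $\geq2$. This poset is $\Sigma_n$-equivariantly equivalent to
$\Pi_n$ \cite{HM}, so the map in question is
$\Sigma^\infty_+\Pi_n\to\Sph$.

Let $\Map_n$ be the space of maps of $\Com_n$-coalgebras. Passing to
algebras takes colimits of operads to limits, so $\Map=\lim\Map_n$.
Put
\[ G(V)=(V^{\otimes n})^{h\Sigma_n},\qquad
   G'(V)=((\Pi_{n+})^\vee\otimes V^{\otimes n})^{h\Sigma_n}. \]
Coalgebras for the two free operads are objects $V$ with a map to $G(V)$
or to $G'(V)$. The mapping space $\Map_G(B,C)$ for the first is the
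fibre over $0$ of the map $f\mapsto\delta f-G(f)\delta$, and similarly
for the second. As $\fib(G\to G')=\Sigma L_n$, we get a fibre sequence
\[ \Map_G(B,C)\to\Map_{G'}(B,C)\to\Map_{\D}(B,\Sigma L_nC). \]
The result follows since
$\Map_n=\Map_{n-1}\times_{\Map_{G'}}\Map_G$.
\end{proof}

\begin{corollary}\label{cor:tower}\
\begin{enumerate}[(i)]
\item There is a natural tower with limit $\Prim C$, with
  $\Prim_1C=C$, and with fibre sequences
  $\Prim_nC\to\Prim_{n-1}C\to\Sigma L_nC$. The resulting map
  $\Prim_{n-1}C\to(C^{\otimes n})^{h\Sigma_n}$ is the projection to $C$
  followed by $\delta$.
\item A colimit-preserving symmetric monoidal functor $u$ induces a map
  of towers $u\Prim_nC\to\Prim_nuC$, given on layers by the canonical
  maps $uL_nC\to L_nuC$.
\item There is a natural equivalence
  $\Prim(\triv V)\simeq\prod_nL_nV$.
\end{enumerate}
\end{corollary}

\begin{proof}
The functor $V\mapsto\Map_n(\triv V,C)$ takes colimits to limits, so it
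is represented by an object $\Prim_nC$. The comultiplications of
$\triv V$ are naturally null, so (i) and (ii) follow from the Yoneda
lemma.

For (iii) we work in $\Fil(\D)$. The object $L_n(rV)_w$ is $L_nV$ for
$n\leq w$ and zero for $n>w$. Applying (ii) to $c$, we see that the
composite
\[ \Prim(\triv rV)_w\to\Prim(\triv V)\to\Prim_w(\triv V) \]
is an equivalence. Hence every map in the tower has a natural section.
\end{proof}

\subsection{The Segal Conjecture and the Frobenius}\label{sub:segal}

For a genuine $G$-spectrum $E$, isotropy separation gives a natural
finite filtration of $E^G$ with quotients $(\Phi^HE)_{hW(H)}$. Here $H$
runs over conjugacy classes of subgroups, smaller ones first, and
$W(H)$ is the Weyl group. For a spectrum $Z$ with $G$-action, let $bZ$
be the associated Borel complete genuine spectrum, and put
$Z^{\tau H}=\Phi^HbZ$. Thus $Z^{\tau C_p}=Z^{tC_p}$. The functor
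$(-)^{\tau G}$ is exact and lax symmetric monoidal, and it kills
objects induced from proper subgroups.

It follows that $Y\mapsto(Y^{\otimes G})^{\tau G}$ is exact, both on
spectra and on $\V$: for a cofibre sequence, the intermediate quotients
in the filtration of the tensor power are induced from proper
subgroups. By the Yoneda lemma \cite[Proposition III.1.2]{NS}, the unit
of $\Sph^{\tau G}$ determines a natural map
$Y\to(Y^{\otimes_{\Sph}G})^{\tau G}$. For $Y\in\V$ we compose it with
the map to the tensor power over $\W$, and get a natural map of spectra
\[ \Delta\colon Y\to(Y^{\otimes G})^{\tau G}. \]
This map is $\operatorname{Aut}(G)$-equivariant for the trivial action
on $Y$, because the unit is.

\begin{proposition}\label{prop:segal}
If $G$ is an elementary abelian $p$-group and $Y\in\V$ is bounded
below, then $\Delta$ is an equivalence.
\end{proposition}

\begin{proof}
We use \cite[Theorem 1.1]{BR}: if $H$ is a $p$-group and $B$ is a
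bounded below spectrum with mod $p$ homology of finite type, then
$(B^{\otimes H})^H\to(B^{\otimes H})^{hH}$ is a $p$-adic equivalence.
We remove the finiteness hypothesis by the method of
\cite[Theorem III.1.7]{NS}, inducting on $|G|$.

\emph{Step 1}: Let $Z=\Fp^{\otimes_{\Sph}G}$. Applied to all
$H\subseteq G$, the cited theorem identifies $bZ$ with the genuine
smash power. Hence $\Fp\to Z^{\tau G}$ is an equivalence, and by
isotropy separation each $\pi_iZ^{hH}$ is finite. The tower
$\{\pi_i(\tau_{\leq n}Z)^{hH}\}_n$ consists of finite groups and has
finite limit, so it is pro-constant. Since $(-)^{hH}$ commutes with
sums of copies of $\tau_{\leq n}Z$, it therefore commutes with sums of
copies of $Z$. Consequently so does $(-)^{\tau G}$.

For $Y_0=\bigoplus_I\Fp$, the spectrum $Y_0^{\otimes_{\Sph}G}$ is the
sum of $\bigoplus_IZ$ and finitely many objects induced from proper
subgroups. Thus $Y_0\to(Y_0^{\otimes_{\Sph}G})^{\tau G}$ is an
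equivalence.

\emph{Step 2}: Let $Y=\W\otimes Y_0$ be a $k$-vector space. Choose a
basis $J$ of $k$ over $\Fp$, so that $\W\simeq\bigoplus_J\Sph$ and
$Y^{\otimes_{\Sph}G}\simeq\Sigma^\infty_+(J^G)\otimes
Y_0^{\otimes_{\Sph}G}$. The inclusion of the summand indexed by the
constant functions $G\to J$ is an equivalence after $(-)^{\tau G}$.
This summand maps by an equivalence to
$Y^{\otimes G}=\W\otimes Y_0^{\otimes_{\Sph}G}$, because the $|G|$th
powers of the elements of $J$ are again a basis. Applying Step~1 to the
underlying $\Fp$-vector space of $Y$ proves the claim for $Y$.

\emph{Step 3}: In general we may replace $Y$ by $Y/p$. By exactness
and Step~2, the claim then holds for every $\tau_{\leq n}Y$. It remains
to see that the target of $\Delta$ takes the Postnikov tower to a limit
diagram. This is true of $(Y^{\otimes G})^{hG}$. The fibre of
$(Y^{\otimes G})^{hG}\to(Y^{\otimes G})^{\tau G}$ is built from the
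spectra $((Y^{\otimes G})^{\tau H})_{hG/H}$ for $H\neq G$. By
induction, $(Y^{\otimes G})^{\tau H}\simeq Y^{\otimes G/H}$. So on
these spectra the connectivity of the map induced by
$Y\to\tau_{\leq n}Y$ tends to infinity.
\end{proof}

For $G=C_p$ the map $\Delta$ is lax symmetric monoidal
\cite[Proposition III.3.1]{NS}. Let $\can$ denote the map from homotopy
fixed points to the Tate construction. The ring map
$\Delta^{-1}\can\colon\W\to\W^{tC_p}\to\W$ is $\sigma^{-1}$, as one
sees by mapping to $\pi_0k^{tC_p}=k$. Hence $\Delta$ gives a symmetric
monoidal equivalence $V^{(1)}\simeq(V^{\otimes p})^{tC_p}$ for bounded
below $V\in\V$.

\begin{definition}
The \emph{Frobenius} of a bounded below coalgebra $C$, counital or not,
is the composite
\[ \varphi\colon C\xrightarrow{\delta}(C^{\otimes p})^{hC_p}
   \xrightarrow{\can}(C^{\otimes p})^{tC_p}\simeq C^{(1)}. \]
We also view it as a $\sigma^{-1}$-semilinear endomorphism of the
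spectrum $C$.
\end{definition}

For counital coalgebras, $\delta$ is the diagonal of a Cartesian
product. So $\varphi$ is a symmetric monoidal transformation from the
forgetful functor to its twist. Since each counital coalgebra is
uniquely a coalgebra object in counital coalgebras, $\varphi$ lifts to
a natural map of coalgebras $C\to C^{(1)}$. The same then holds in the
non-counital case. We define
\[ C^{\perf}=\colim\,(C\to C^{(1)}\to C^{(2)}\to\cdots). \]
On underlying spectra all of these maps are $\varphi$, so
$H_*C^{\perf}=H_*C[\varphi^{-1}]$. Hence $C^{\perf}$ is perfect, and it
vanishes exactly when $C$ is infinitesimal.

\begin{lemma}\label{lem:perf}
If $P$ is perfect, then $\Map(C^{\perf},P)\simeq\Map(C,P)$, for maps of
coalgebras as well as for maps of counital coalgebras.
\end{lemma}

\begin{proof}
Write $P=R^{(1)}$, with $R$ perfect. By naturality, the composite
$\Map(C,R)\simeq\Map(C^{(1)},P)\to\Map(C,P)$ is composition with the
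equivalence $\varphi\colon R\to P$. Apply this to every $C^{(j)}$.
\end{proof}

\subsection{The Layers}\label{sub:layers}

We can now compute the difference between $L_n$ and $D_n$.

\begin{theorem}\label{thm:layers}
For bounded below $V\in\V$ there is a natural cofibre sequence
\[ D_nV\to L_nV\to\Sigma^{-1}(D_{n/p}V)^{(1)}, \]
where the last term is zero if $p\nmid n$. For $n=p$, the composite
$\Sigma L_pV\to(V^{\otimes p})^{h\Sigma_p}\to(V^{\otimes p})^{tC_p}$
has fibre $\Sigma D_pV$.
\end{theorem}

\begin{proof}
Let $Z=V^{\otimes n}$. Since $K_n$ is a finite $\Sigma_n$-complex,
$L_nV$ is the genuine fixed points of $K_n^\vee\otimes bZ$. It
therefore has a natural $\W$-linear filtration with quotients
\[ Q_H=\bigl((K_n^H)^\vee\otimes Z^{\tau H}\bigr)_{hW(H)}. \]
The first of these is $D_nV$. If $H$ is not a $p$-group then
$Z^{\tau H}=0$. Indeed, the transfer of $1$ from a Sylow $p$-subgroup
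is a unit in $\pi_0\W^{hH}$, and it vanishes in $\pi_0\W^{\tau H}$.

For $p$-groups we use the following result of Arone--Dwyer--Lesh
\cite{ADL} and Arone--Brantner \cite[\S1, Fixed Points]{AB}. The space
$K_n^H$ is contractible unless $H\cong\Fp^j$ acts freely on
$\{1,\dots,n\}$. In that case, with $n=p^jm$ and $j\geq1$, there is an
equivariant equivalence
\[ K_n^H\simeq W(H)_+\wedge_{\GL_j(\Fp)\times\Sigma_m}
   (\Sigma T_j^\diamond\wedge K_m), \]
where $T_j$ is the poset of proper non-zero subspaces of $\Fp^j$. For
such $H$ we have $Z=(V^{\otimes m})^{\otimes H}$. By
Proposition~\ref{prop:segal}, $Z^{\tau H}\simeq V^{\otimes m}$ as
spectra, with $\GL_j(\Fp)$ acting trivially. Hence
\[ Q_H\simeq\bigl((\Sigma T_j^\diamond)^\vee\bigr)_{h\GL_j(\Fp)}
   \otimes D_mV. \]

The mod $p$ homology of $\Sigma T_j^\diamond$ is the Steinberg module,
in degree $j$. For $j\geq2$ this module is projective, irreducible and
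non-trivial, so $Q_H=0$. For $j=1$ we have $\Sigma T_1^\diamond=S^1$,
and $\GL_1(\Fp)$ has order prime to $p$. So in this case
$Q_H\simeq\Sigma^{-1}(D_mV)^{(1)}$ as a $\W$-module. There is exactly
one conjugacy class of such subgroups if $p\mid n$, which gives the
cofibre sequence.

When $n=p$, the map $S^0\to\Pi_p^\diamond$ is an equivalence on
$C_p$-fixed points. The composite in the statement therefore induces on
$\Sigma Q_{C_p}$ the transfer
$(Z^{tC_p})_{h\GL_1(\Fp)}\to Z^{tC_p}$, which is an equivalence.
\end{proof}

\begin{corollary}\label{cor:est}
The functor $L_n$ preserves sifted colimits of uniformly bounded below
diagrams in $\V$. Moreover, if $f\colon V\to V'$ is an $e$-map between
$d$-connective objects with $d\geq1$, then:
\begin{enumerate}[(i)]
\item $L_nV$ is $\lceil n/p\rceil(d-1)$-connective, and $L_nf$ is an
  $(e-1)$-map.
\item If $d\geq2$ and $G$ is $D_p$, or $L_n$ with $n\neq1,p$, then $GV$
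  is $(2d-2)$-connective and $Gf$ is an $e$-map.
\end{enumerate}
\end{corollary}

\begin{proof}
The functor $D_m$ preserves sifted colimits, $D_mV$ is
$(m(d-1)+1)$-connective, and $D_mf$ is an $(e+(m-1)(d-1))$-map. Now
apply Theorem~\ref{thm:layers}.
\end{proof}

\begin{proposition}\label{prop:approx}
Let $C$ be a $d$-connective coalgebra in $\V$, with $d\geq2$.
\begin{enumerate}[(i)]
\item $\Prim C$ is $(d-1)$-connective. There is a natural map
  $\Prim C\to\fib(\varphi)$ whose fibre $E(C)$ is $(2d-2)$-connective.
\item $\Pt(C)$ is connected and $p$-complete. The map
  $\Pt(C)\to\Omega^\infty C$ lifts to a map
  $\Pt(C)\to\Omega^\infty\fib(\varphi-1)$ with $(2d-2)$-connective
  fibre.
\item If $f$ is an $e$-map of $1$-connective coalgebras, then
  $\Prim f$ is an $(e-2)$-map. If the coalgebras are simply connected,
  then $E(f)$ is an $e$-map and $\pi_j\Pt(f)$ is bijective for
  $j\leq e-3$.
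\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:tower}(i), the composite
$\Prim_{p-1}C\to\Sigma L_pC\to C^{(1)}$ is the projection to $C$
followed by $\varphi$. This gives a map $\Prim_pC\to\fib(\varphi)$. By
Theorem~\ref{thm:layers}, $E(C)$ is the limit of a tower with layers
$D_pC$ and $L_nC$ for $n\neq1,p$. The connectivity of these layers
tends to infinity, so (i) follows from Corollary~\ref{cor:est}.

For (ii), apply Proposition~\ref{prop:tower} with
$B=\widetilde{\W}[S^0]$, whose underlying object is $\one$. This writes
$\Pt(C)$ as the limit of a tower of principal fibrations with fibres
$\Omega^\infty L_nC$. These fibres are connected and $p$-complete, and
their connectivity tends to infinity. For $x\colon\one\to C$,
naturality of $\Delta$ identifies the image of
$\delta x-x^{\otimes p}\delta$ in $(C^{\otimes p})^{tC_p}$ with
$\Delta(\varphi x-x)$. We now argue as in (i).

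Part (iii) follows by applying Corollary~\ref{cor:est} to the maps
induced on the layers of these towers.
\end{proof}

\begin{corollary}\label{cor:cons}
The functor $\Prim$ detects equivalences between simply connected
infinitesimal coalgebras.
\end{corollary}

\begin{proof}
Suppose that $\Prim f$ is an equivalence and that $Q=\cofib(f)$ is
$e$-connective. The fibre of $\varphi$ on $Q$ is $\Sigma\cofib E(f)$,
which is $(e+1)$-connective. Hence $\varphi$ is injective on $H_eQ$. It
is also locally nilpotent, so $H_eQ=0$. Induction on $e$ gives $Q=0$.
\end{proof}

\subsection{Fibres of Coalgebra Maps}\label{sub:fibres}

Limits of coalgebras are not usually computed on underlying objects.
Over a simply connected base, however, we have the following
Eilenberg--Moore formula.

\begin{lemma}\label{lem:EM}
Let $\D$ be $\V$ or $\Fil(\V)$, and let $Q\in\coAlg(\D)$ be
$2$-connective.
\begin{enumerate}[(i)]
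\item If $B$ is a connective counital coalgebra over $Q_+$, then the
  underlying object of $B\times_{Q_+}\one$ is
  $\Tot(B\otimes Q_+^{\otimes\bullet})$. It is thus naturally the limit
  of a tower with layers $B\otimes(\Sigma^{-1}Q)^{\otimes s}$, for
  $s\geq0$.
\item Let $C\to Q$ be a map of coalgebras with $C$ connective. Let $F$
  be its fibre in $\coAlg(\D)$ and $N$ its fibre in $\D$. Then $F$ is
  naturally the limit of a tower with layers
  $N\otimes(\Sigma^{-1}Q)^{\otimes s}$, for $s\geq0$. In particular,
  $F$ and $N$ have the same connectivity.
\item The fibres in (ii) commute with filtered colimits, with $c$, and
  with perfection. For $\D=\V$, if $C$ and $Q$ are both perfect, both
  infinitesimal, or both locally finite, then so is $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pullback in (i) is the totalization in counital coalgebras of
$Y^\bullet=B\otimes Q_+^{\otimes\bullet}$. The $s$th layer of its Tot
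tower in $\D$ is $s$-connective. Tensoring with a bounded below object
therefore preserves this totalization, and it follows that
$(\Tot Y^\bullet)^{\otimes m}\simeq\Tot((Y^\bullet)^{\otimes m})$ for
all $m$. The forgetful functor creates any limit that commutes with
tensor powers in this way, by the dual of the proof of
\cite[Proposition 3.2.3.1]{HA}. This proves (i). For (ii), take the
fibre of the map of towers induced by $C_+\to Q_+$.

The first claim in (iii) holds because the connectivity of the layers
tends to infinity uniformly. This also settles the perfect and
infinitesimal cases. The locally finite case follows from (i), since
locally finite $\varphi$-modules are closed under tensor products,
subquotients and extensions.
\end{proof}

\begin{definition}
The \emph{Ganea tower} of a simply connected coalgebra $C$ is the tower
of coalgebras under $C$ given by
\[ B_0=0,\qquad Q_i=\cofib(C\to B_i),\qquad
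   B_{i+1}=\fib(B_i\to Q_i). \]
\end{definition}

\begin{lemma}\label{lem:ganea}
If $C$ is $d$-connective with $d\geq2$, then $B_i$ is $d$-connective
and $Q_i$ is $(d+1+i)$-connective. If $C$ is perfect or infinitesimal,
then so are all the $B_i$ and $Q_i$.
\end{lemma}

\begin{proof}
We have $Q_0=\Sigma C$. The fibre of $B_i\to Q_i$ in $\V$ is $C$, and
$C\to B_{i+1}$ is a section of the projection to the bottom layer in
Lemma~\ref{lem:EM}(ii). Hence $Q_{i+1}$ is the limit of a tower with
layers $C\otimes(\Sigma^{-1}Q_i)^{\otimes s}$ for $s\geq1$. Both claims
follow by induction, using Lemma~\ref{lem:EM}(iii) for the second.
\end{proof}

\begin{proposition}\label{prop:vanish}
Let $C$ be a simply connected coalgebra. If $C$ is perfect, then
$\Prim C\simeq0$. If $C$ is infinitesimal, then $\Pt(C)$ is
contractible.
\end{proposition}

\begin{proof}
Let $G$ be $\Prim$ in the first case and $\Pt$ in the second. Let
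$e(d)\leq\infty$ be the least connectivity of $G(C)$ as $C$ ranges over
the $d$-connective coalgebras of the given kind. The map $\varphi$,
respectively $\varphi-1$, is an equivalence, so $e(d)\geq2d-2$ by
Proposition~\ref{prop:approx}.

Since $G$ preserves fibres, each $G(B_i)$ in the Ganea tower of such a
$C$ is $(e(d+1)-1)$-connective. By Proposition~\ref{prop:approx}(iii),
so is $G(C)$. Hence $e(d)\geq e(d+N)-N\geq2d+N-2$ for all $N$.
\end{proof}

\section{Koszul Duality}\label{sec:kd}

The monad $\Prim\circ\triv$ is an infinite product, and to do Koszul
duality we must replace it by the corresponding sum. We do this in
\S\ref{sub:lie} by passing to filtered objects, where the two agree. In
\S\ref{sub:fil} we prove duality for filtered objects and derive the
basic properties of $\CE$. Theorems~\ref{thm:A} and \ref{thm:B} are
then proved in \S\ref{sub:main}.

\subsection{Partition Lie Algebras}\label{sub:lie}

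Let $\F\subseteq\Fil(\V)$ be the full subcategory of objects with
$V_0=0$. The functor $c\colon\F\to\V$ has the fully faithful right
adjoint $r$. We call an object or a diagram in $\F$ \emph{bounded} if,
for each $w$, its values in degree $w$ are uniformly bounded below. Let
$V^{\leq w}$ be the filtered object that agrees with $V$ up to degree
$w$ and is constant from there on.

\begin{lemma}\label{lem:fil}
Let $V\in\F$ and $n\geq2$.
\begin{enumerate}[(i)]
\item $L_n(V)_w$ vanishes for $w<n$. In general it has a natural finite
  filtration whose quotients are natural retracts of
  $L_n(\bigoplus_{i<w}\gr_iV)$.
\item $L_n$ preserves sifted colimits of bounded diagrams in $\F$.
\item If $V$ is $d$-connective for some $d$, then
  $cL_nV\simeq L_ncV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter $L_n(V)_w$ by the objects $L_n(V)_u$ for $u\leq w$. As $\gr$
preserves limits and tensor products, the quotients are the weight $u$
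parts of $L_n(\gr V)$. These vanish for $u<n$ and involve $\gr_iV$ only
for $i<w$. This proves (i), and (ii) follows by
Corollary~\ref{cor:est}. Part (iii) is clear when $V$ is eventually
constant, and in general we write $V=\colim_wV^{\leq w}$.
\end{proof}

Write $\Prim^{\F}$ for primitives in $\F$, and let $T$ be the monad
$\Prim^{\F}\circ\triv$. By Corollary~\ref{cor:tower}(iii) and
Lemma~\ref{lem:fil}(i), its underlying functor is $\bigoplus_nL_n$.

The endofunctors of $\F$ that preserve filtered colimits form a
monoidal subcategory of all endofunctors. Its inclusion has a right
adjoint, given by left Kan extension from the compact objects. Applying
this right adjoint to $T$ gives a monad $M$ with a map of monads
$M\to T$. In the same way, let $\LL\colon\V\to\V$ be the functor
obtained from $\bigoplus_nL_n$ by left Kan extension from the compact
objects.

\begin{proposition}\label{prop:monad}\
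\begin{enumerate}[(i)]
\item $MV\simeq TV$ for bounded $V\in\F$, and
  $\LL V\simeq\bigoplus_nL_nV$ for bounded below $V\in\V$.
\item $M$ and $\LL$ preserve sifted colimits, and $cM\simeq\LL c$.
\item There is a natural cofibre sequence
  $\Lie(V)\to\LL V\to\Sigma^{-1}\Lie(V)^{(1)}$ for all $V\in\V$.
\end{enumerate}
\end{proposition}

\begin{proof}
A bounded $V$ is the colimit of the objects
$\Sigma^{-1}V^{\leq w}/p^j$. A $d$-connective filtered $\W$-module is a
filtered colimit of finite $d$-connective ones, and these become
compact in $\F$ modulo $p^j$. Thus $V$ is obtained from compact objects
by iterated filtered colimits of bounded diagrams. Both $M$ and $T$
preserve such colimits, which proves (i) for $M$. The same argument
applies to $\LL$.

Any diagram is the filtered colimit of its degreewise truncations
$\tau_{\geq-j}$, which are bounded diagrams. So the first part of (ii)
follows from (i), Lemma~\ref{lem:fil}(ii) and
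Corollary~\ref{cor:est}. On compact objects, the remaining claims are
Lemma~\ref{lem:fil}(iii) and Theorem~\ref{thm:layers}. They extend to
all objects by filtered colimits.
\end{proof}

By (ii), the monad $M$ preserves the maps inverted by $c$. It therefore
descends along this localization \cite[Proposition 2.2.1.9]{HA}. This
makes $\LL\simeq cMr$ a monad, and $r$ identifies $\Alg_{\LL}(\V)$ with
the full subcategory of $\Alg_M(\F)$ of algebras whose underlying
object lies in the image of $r$.

\begin{definition}
A \emph{partition Lie algebra} over $\W$ is an $\LL$-algebra.
\end{definition}

\begin{remark}
Over a field, $\bigoplus_nL_nV$ is the formula of \cite{BM} for the
free spectral partition Lie algebra on a bounded above module. This is
the reason for the name.
\end{remark}

Through the map $M\to T$, the functor $\Prim^{\F}$ lifts to a functor
$\coAlg(\F)\to\Alg_M(\F)$. The lift has a left adjoint $\CE^{\F}$,
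which takes the free algebra on $V$ to $\triv V$. In general
$\CE^{\F}\g\simeq|\triv M^\bullet\g|$.

The right adjoint of $c\circ\CE^{\F}\colon\Alg_M(\F)\to\coAlg(\V)$ is
$r\circ\Prim$ on underlying objects, since $c$ commutes with $\triv$.
So it lands in $\Alg_{\LL}(\V)$. This gives the adjunction
$\CE\dashv\Prim$ of Theorem~\ref{thm:A}, with
$\CE(\g)=c\CE^{\F}(r\g)$.

\subsection{The Filtered Case}\label{sub:fil}

The following is an analogue of pro-nilpotent Koszul duality
\cite{FG}.

\begin{proposition}\label{prop:fil}\
\begin{enumerate}[(i)]
\item $\Prim^{\F}$ is conservative.
\item If $\g\in\Alg_M(\F)$ is bounded, then the unit
  $\g\to\Prim^{\F}\CE^{\F}\g$ is an equivalence.
\item If $\g$ is $d$-connective with $d\geq1$, then so is
  $\CE^{\F}\g$. Moreover, $\CE^{\F}$ preserves $e$-maps between
  $1$-connective algebras.
\end{enumerate}
\end{proposition}

\begin{proof}
For $C\in\coAlg(\F)$, Corollary~\ref{cor:tower} gives a natural cofibre
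sequence
\begin{equation}\label{eq:w}
  (\Prim^{\F}C)_w\to C_w\to R_w(C),
\end{equation}
where $R_w(C)$ has a finite filtration with quotients
$\Sigma L_n(C)_w$ for $2\leq n\leq w$. By Lemma~\ref{lem:fil}(i), these
depend only on the degrees below $w$. So (i) follows by induction on
$w$.

For (ii), note that $(TV)_w$ is the sum of $V_w$ and of terms whose
connectivity is bounded in terms of that of the $V_i$ with $i<w$. By
induction on $w$, the objects $(T^s\g)_w$ are bounded below uniformly
in $s$. Hence $M^\bullet\g\simeq T^\bullet\g$ is a bounded diagram. By
\eqref{eq:w} and Lemma~\ref{lem:fil}(ii), $\Prim^{\F}$ then preserves
the geometric realization of $\triv M^\bullet\g$. So the unit of $\g$
is the colimit of the units of the free algebras in its bar resolution.
These are the equivalences $M(M^s\g)\to T(M^s\g)$.

For (iii), put $C=\CE^{\F}\g$, so that the first term of \eqref{eq:w}
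is $\g_w$. If $C_i$ is $d$-connective for $i<w$, then so is $R_w(C)$,
by Lemma~\ref{lem:fil}(i) and Corollary~\ref{cor:est}(i). Hence so is
$C_w$. The same induction, with the second half of
Corollary~\ref{cor:est}(i), proves the claim about maps.
\end{proof}

\begin{proposition}\label{prop:CE}
Let $\g$ be a $d$-connective partition Lie algebra, with $d\geq1$.
\begin{enumerate}[(i)]
\item $\CE\g$ is $d$-connective and infinitesimal. The functor $\CE$
  preserves $e$-maps between $1$-connective algebras.
\item $\CE$ preserves the fibre of any map $\g\to\h$ where $\h$ is
  $2$-connective.
\item If $d\geq2$, then the unit $\g\to\Prim\CE\g$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $C=\CE^{\F}(r\g)$. The connectivity claims in (i) follow from
Proposition~\ref{prop:fil}(iii). The object $(C^{\otimes p})_w$ is
unchanged if we replace $C$ by $C^{\leq w-1}$. So its map to
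$(cC)^{\otimes p}$ factors equivariantly through
$(C_{w-1})^{\otimes p}$. By naturality of $\Delta$, the Frobenius of
$cC$ carries the image of $H_*C_w$ into the image of $H_*C_{w-1}$.
Since $C_0=0$, it is locally nilpotent.

For (ii), let $\mathfrak{f}$ be the fibre. The map
\[ \CE^{\F}r\mathfrak{f}\to\fib(\CE^{\F}r\g\to\CE^{\F}r\h) \]
becomes an equivalence after applying $\Prim^{\F}$, by
Proposition~\ref{prop:fil}(ii). It is therefore an equivalence. As
$\CE^{\F}r\h$ is $2$-connective, $c$ preserves this fibre by
Lemma~\ref{lem:EM}(iii).

In (iii), Proposition~\ref{prop:fil}(ii) identifies the unit with the
comparison map $c\Prim^{\F}C\to\Prim cC$. This is an equivalence at
each finite stage of the arity tower, by Corollary~\ref{cor:tower}(ii)
and Lemma~\ref{lem:fil}(iii). Since $C$ is $2$-connective, $L_n(cC)$
and all the $L_n(C)_w$ are $\lceil n/p\rceil$-connective. Hence we may
pass to the limit.
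\end{proof}

\subsection{The Duality Theorem}\label{sub:main}

The primitives of a simply connected coalgebra are in general only
$1$-connective, so Proposition~\ref{prop:CE}(iii) does not apply to
them. We bridge this gap with the Ganea tower.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $C^{\infl}$ be the fibre of $C\to C^{\perf}$ in coalgebras. By
Lemma~\ref{lem:EM}(iii) its perfection vanishes, so it is
infinitesimal. By Proposition~\ref{prop:vanish}, the map
$\Prim C^{\infl}\to\Prim C$ is an equivalence. The counit for
$C^{\infl}$ thus gives a natural map
\[ \gamma_C\colon\CE\Prim C\to C^{\infl}, \]
which we must show is an equivalence.

First suppose that $C$ is $3$-connective. Then $\Prim C$ and
$C^{\infl}$ are $2$-connective. By Proposition~\ref{prop:CE}(iii) and
the triangle identity, $\Prim\gamma_C$ is an equivalence. The source
and target of $\gamma_C$ are simply connected and infinitesimal, so
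$\gamma_C$ is an equivalence by Corollary~\ref{cor:cons}.

In general, consider the Ganea tower of $C$. Each $Q_i$ is
$3$-connective. The fibre sequence $B_{i+1}\to B_i\to Q_i$ is preserved
by $\CE\Prim$, by Proposition~\ref{prop:CE}(ii). It is also preserved
by $(-)^{\infl}$, by Lemma~\ref{lem:EM}(iii). By induction, each
$\gamma_{B_i}$ is therefore an equivalence. Both functors take
$C\to B_i$ to maps whose connectivity tends to infinity with $i$. For
$\CE\Prim$ this follows from Propositions~\ref{prop:approx}(iii) and
\ref{prop:CE}(i), and for $(-)^{\infl}$ from Lemma~\ref{lem:EM}(ii).
Hence $\gamma_C$ is an equivalence.

The map $C^{\infl}\to C$ is an equivalence exactly when $C$ is
infinitesimal. If $\Prim C=0$, then $C^{\infl}=0$, so
$C\simeq C^{\perf}$ by Lemma~\ref{lem:EM}(ii). The converse is
Proposition~\ref{prop:vanish}.
\end{proof}

\begin{definition}\label{def:sc}
Let $\mathcal{N}$ be the smallest class of partition Lie algebras that
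contains the $2$-connective ones, and contains the fibre of each map
from a member of $\mathcal{N}$ to a $2$-connective algebra. We call
$\g$ \emph{nilpotent} if for every $e$ it admits an $e$-map to a member
of $\mathcal{N}$. We call $\g$ \emph{simply connected} if it is
nilpotent and $H_1(\CE\g)=0$.
\end{definition}

Every $2$-connective algebra is simply connected, and every nilpotent
algebra is $1$-connective. Classes in degree $1$ have to be allowed
because $\LL$ has a unary operation of degree $-1$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The monad and the adjunction were constructed in \S\ref{sub:lie}. The
unit is an equivalence on $\mathcal{N}$ by
Proposition~\ref{prop:CE}(ii) and (iii). It is then an equivalence on
all nilpotent algebras, by Propositions~\ref{prop:CE}(i) and
\ref{prop:approx}(iii). If $\g$ is simply connected, then $\CE\g$ is
simply connected and infinitesimal by Proposition~\ref{prop:CE}(i).

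Conversely, let $C$ be simply connected and infinitesimal. The counit
$\CE\Prim C\to C$ is an equivalence by Theorem~\ref{thm:B}. The
algebras $\Prim B_i$ obtained from the Ganea tower lie in
$\mathcal{N}$, so $\Prim C$ is nilpotent by
Proposition~\ref{prop:approx}(iii). It is simply connected because
$H_1C=0$.
\end{proof}

\section{Classification of Simply Connected Coalgebras}
\label{sec:class}

From now on $k$ is algebraically closed. In \S\ref{sub:descent} we show
that coalgebras over the chains of a space are local systems, and in
\S\ref{sub:perfect} we identify the perfect locally finite coalgebras
with spaces. In \S\ref{sub:class} we combine these results with Koszul
duality.

\subsection{Descent}\label{sub:descent}

Let $\mathcal{K}$ be the $\infty$-category of connective counital
coalgebras in $\V$.

\begin{proposition}\label{prop:descent}
If $X$ is a simply connected space, then
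\[ \colim\colon\Fun(X,\mathcal{K})\to\mathcal{K}_{/\W[X]} \]
is an equivalence. Its inverse takes $B$ to the local system
$x\mapsto B\times_{\W[X]}\W[\{x\}]$.
\end{proposition}

\begin{proof}
The stated formula defines a right adjoint. Choose $x\in X$ and apply
Lemma~\ref{lem:EM}(i) with $Q=\widetilde{\W}[X]$. Each layer of the
tower preserves colimits in $B$, and the $s$th layer raises
connectivity by $s$. So the right adjoint preserves colimits. Looking
at the lowest homology of a cofibre shows that it is also conservative.

It thus suffices to check that the unit is an equivalence on the left
Kan extensions $x_!A$ for $A\in\mathcal{K}$, since these generate under
colimits. At $x$, this unit is the product of $A$ with the map
\[ \W[\Omega X]\to\one\times_{\W[X]}\one\simeq\Tot\W[X^\bullet]. \]
This map is an isomorphism on homology, because the Eilenberg--Moore
spectral sequence converges for a simply connected base \cite{Dw}.
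\end{proof}

In particular, $\widetilde{\W}[-]$ preserves the fibre of any pointed
map $Y\to X$ with $X$ simply connected, since
$\W[Y]\simeq\colim_{x\in X}\W[Y_x]$.

\subsection{Perfect Coalgebras}\label{sub:perfect}

We use two standard facts about a locally finite $\varphi$-module over
$k$. It is the direct sum of a locally nilpotent part and a part where
$\varphi$ is bijective. The second part is spanned by its fixed
vectors, and $\varphi-1$ is surjective on it.

\begin{proposition}\label{prop:mandell}
The adjunction $\widetilde{\W}[-]\dashv\Pt$ restricts to an equivalence
between pointed simply connected $p$-complete spaces and simply
connected coalgebras that are perfect and locally finite.
\end{proposition}

\begin{proof}
By naturality, the Frobenius of $\widetilde{\W}[X]=\W\otimes X$ is
$\sigma^{-1}\otimes X$. So this coalgebra is perfect and locally
finite. The sequence $\Sph\to\W\xrightarrow{\sigma^{-1}-1}\W$ is a
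fibre sequence of $p$-complete spectra, as one checks on homology. It
splits because $\W$ is a sum of copies of $\Sph$.

Suppose $X$ is $p$-complete and $d$-connective. By the preceding
paragraph, Proposition~\ref{prop:approx}(ii) and Freudenthal's theorem,
the unit $X\to\Pt\widetilde{\W}[X]$ is an isomorphism on $\pi_j$ for
$j<2d-2$. The functor $\Pt\widetilde{\W}[-]$ preserves fibres of maps
to simply connected spaces. Writing $K(A,n)=\Omega^NK(A,n+N)$ and
letting $N$ grow, we see that the unit is an equivalence for $K(A,n)$
when $n\geq2$ and $A$ is derived $p$-complete. By induction it is an
equivalence for each Postnikov stage of $X$. By
Proposition~\ref{prop:approx}(iii) it is then an equivalence for $X$.

Now let $P$ be perfect, locally finite and $d$-connective, with
$d\geq2$. Since $\varphi-1$ is surjective on homology,
$\fib(\varphi-1)$ is $d$-connective.
Proposition~\ref{prop:approx}(ii) shows that $\Pt(P)$ is simply
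connected and $p$-complete, and that
\begin{equation}\label{eq:span}
  \text{the image of $\pi_d\Pt(P)$ spans $H_dP$.}
\end{equation}
Let $F$ be the fibre of the counit $\widetilde{\W}[\Pt P]\to P$. The
counit is surjective on $H_2$ by \eqref{eq:span}. So by
Lemma~\ref{lem:EM}, $F$ is simply connected, perfect and locally
finite. The triangle identity shows that $\Pt(F)$ is contractible.
Applying \eqref{eq:span} to $F$ gives $F=0$. Hence the counit is an
equivalence, by Lemma~\ref{lem:EM}(ii).
\end{proof}

\subsection{The Classification}\label{sub:class}

Let $\mathcal{I}$ be the $\infty$-category of simply connected
infinitesimal coalgebras. Let $\mathcal{P}$ be the $\infty$-category of
pairs $(X,A)$, where $X$ is a simply connected $p$-complete space and
$A\colon X\to\mathcal{I}$ is a functor. A morphism $(X,A)\to(X',A')$
consists of a map $f\colon X\to X'$ and a natural transformation
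$A\to f^*A'$. Define
\[ \Psi\colon\mathcal{P}\to\mathcal{K},\qquad
   \Psi(X,A)=\colim_{x\in X}(A_x)_+. \]

\begin{proposition}\label{prop:ff}
The functor $\Psi$ is fully faithful, and its values are locally
finite.
\end{proposition}

\begin{proof}
The counits and coaugmentations of the $(A_x)_+$ make $\W[X]$ a retract
of $\Psi(X,A)$. The complementary summand $\colim_XA$ is infinitesimal.
So $\Psi(X,A)$ is locally finite, and the retraction exhibits $\W[X]$
as its perfection. Lemma~\ref{lem:perf} and
Proposition~\ref{prop:mandell} then give
\[ \Map(\Psi(X,A),\W[X'])\simeq\Map(\W[X],\W[X'])\simeq\Map(X,X'). \]
It remains to compare mapping spaces over a fixed $f\colon X\to X'$. By
Proposition~\ref{prop:descent},
\[ \Map_{/\W[X']}(\Psi(X,A),\Psi(X',A'))\simeq\Map(f_!A_+,A'_+)
   \simeq\Map(A_+,f^*A'_+), \]
where the last two spaces consist of maps of local systems in
$\mathcal{K}$. Finally, $(-)_+\colon\mathcal{I}\to\mathcal{K}$ is fully
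faithful. Indeed, for $B,B'\in\mathcal{I}$ the space $\Map(B,B')$ is
the fibre of $\Map_{\mathcal{K}}(B_+,B'_+)\to\Pt(B')$, and $\Pt(B')$ is
contractible by Proposition~\ref{prop:vanish}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $\one=\Psi(*,0)$, Proposition~\ref{prop:ff} identifies the space
of coaugmentations of $\Psi(X,A)$ with $X$. So $\Psi$ induces a fully
faithful functor from pairs with $X$ pointed to simply connected
locally finite coalgebras, and $X$ is recovered by $\Pt$.

To see that this functor is essentially surjective, let $C$ be simply
connected and locally finite. The map $H_*C\to H_*C^{\perf}$ is the
projection onto the summand where $\varphi$ is bijective. Hence
$C^{\perf}$ is locally finite, and
$C^{\perf}\simeq\widetilde{\W}[X]$ for some $X$ by
Proposition~\ref{prop:mandell}. The surjectivity of this projection
also shows, by Lemma~\ref{lem:EM}(ii), that $C^{\infl}$ is simply
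connected.

By Proposition~\ref{prop:descent}, $C_+$ is the colimit of a local
system on $X$ whose fibre at the base point is $(C^{\infl})_+$. Since
$X$ is connected and $(-)_+$ is fully faithful on $\mathcal{I}$, this
local system lifts to a functor $A\colon X\to\mathcal{I}$. Thus
$C_+\simeq\Psi(X,A)$.

By Theorem~\ref{thm:A}, giving $A$ is equivalent to giving the local
system $\g=\Prim A$ of simply connected partition Lie algebras. Its
fibre at the base point is $\Prim C^{\infl}\simeq\Prim C$. The last
assertion of the theorem follows from Theorem~\ref{thm:B} and
Proposition~\ref{prop:mandell}.
\end{proof}

\end{document}
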